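\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathrsfs,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_l}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
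\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sht}{Sht}

\begin{document}
\title{Rank 2 Local Systems, Trace Denominators, and Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rank 2 local systems on a complete curve over a finite field come from a Shimura curve, with no restriction on the field of Frobenius traces. One criterion bounds the denominators of the traces. Another asks for infinitely many correspondences preserving the local system. These are the analogues in characteristic $p$ of the arithmeticity theorems of Takeuchi and Margulis. We show that such local systems come from abelian schemes, as Krishnamoorthy and P\'al conjectured. The correspondences are obtained by deforming divisors on moduli surfaces of shtukas.
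\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma\subset PSL_2(\mathbb R)$ be a cocompact lattice and let $E_\Gamma$ be the field generated by its traces in the adjoint representation. Two classical criteria decide whether $\Gamma\backslash\mathbb H$ is a Shimura curve.

\begin{thm*}[Takeuchi \cite{Tak}, Margulis \cite{Mar}]
The following are equivalent.
\begin{itemize}
\item $E_\Gamma$ is a number field, the adjoint traces are algebraic integers, and they are bounded in every complex embedding of $E_\Gamma$ but the given one.
\item $\Gamma$ has infinite index in its commensurator.
\item $\Gamma$ is arithmetic.
\end{itemize}
\end{thm*}

We prove a version of this theorem over $\F_q$. The first condition is replaced by a numerical one.

\begin{defn}\label{def:d}
Let $C/\F_q$ be a complete curve. A rank 2 $\Ql$-local system $\sL$ on $C$ is \emph{admissible} if it is irreducible, with trivial determinant and infinite geometric monodromy. For a closed point $x$ with residue field of order $q_x$, let $t_x$ be the trace of Frobenius on $\Ad\sL=\mathrm{Sym}^2\sL$. Let $E$ be the number field generated by the $t_x$, and put
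\[
\mathfrak d_x=\{a\in\cO_E: at_x\in\cO_E\},\qquad
d(\sL)=\sup_x\frac{\log N\mathfrak d_x}{\log q_x}.
\]
\end{defn}

We will see that $d(\sL)$ is an integer between $1$ and $[E:\Q]$.

\begin{defn}\label{def:pair}
Let $X$ be a complete curve over $\F=\overline{\F}_p$ and $\sM$ a rank 2 $\Ql$-local system on $X$ with trivial determinant. We call $(X,\sM)$ a \emph{Shimura pair} if $X$ has a smooth proper lift $\tilde X$ over the integers of a finite extension $\Phi$ of $W(\F)[1/p]$ such that, for suitable isomorphisms $\overline\Phi\cong\mathbb C\cong\Ql$,
\begin{itemize}
\item $\tilde X(\mathbb C)=\Gamma\backslash\mathbb H$ with $\Gamma$ a torsion-free arithmetic lattice, and
\item the homomorphism $\Gamma\to\pi_1(X)\to PGL_2(\Ql)$ given by specialization and $\sM$ is conjugate to the inclusion of $\Gamma$.
\end{itemize}
\end{defn}

As in \cite{Kri}, we do not require $\Gamma$ to be a congruence group.

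Our starting point is a theorem of Krishnamoorthy \cite[Theorem 8.9]{Kri}. For $q$ a square, he attaches to each admissible $\sL$ with \emph{rational} traces a generically versal Barsotti-Tate group $\sG$ of height 2 and dimension 1. He conjectures that such an $\sL$ comes from fake elliptic curves. He proves that $C$ is the reduction of a Shimura curve under two further hypotheses: that $\sG$ is everywhere versal, and that an \'etale correspondence without a core preserves $\sL$ \cite[Theorem 10.11]{Kri}. For arbitrary traces, Krishnamoorthy and P\'al later made the following conjecture, which we state for complete curves.

\begin{conjecture}[Conjecture R2 of \cite{KP}]\label{conj}
If $\sL$ is admissible, there is an abelian scheme $A\to C$ whose $R^1$ with $\Ql$-coefficients is a nonzero multiple of the sum of the companions of $\sL(-1/2)$.
\end{conjecture}

On an affine curve, with infinite monodromy around a puncture, the corresponding statement is a theorem of Drinfeld (see \cite[Section 1]{KP}). His proof uses Drinfeld modular curves and needs the puncture. Our main result is the following.

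\begin{thm*}[Theorem \ref{thm:main}]
Let $\sL$ be an admissible local system on a complete curve $C/\F_q$. The following are equivalent.
\begin{enumerate}
\item $d(\sL)=1$; that is, $N\mathfrak d_x\le q_x$ for all $x$.
\item There are infinitely many integral curves in $(C\times C)_\F$, finite and separable over both factors, on whose normalization the two pullbacks of $\Ad\sL$ are isomorphic.
\item There are a connected finite \'etale cover $C'\to C_\F$, a Shimura pair $(X,\sM)$, and a nonconstant map $C'\to X$ such that $\sL$ and $\sM$ have isomorphic pullbacks to $C'$.
\end{enumerate}
If these hold, then $E_\Gamma\cong E$ and Conjecture \ref{conj} is true for $\sL$. Moreover $X$ can be chosen to carry an everywhere versal Barsotti-Tate $\cO_{E_v}$-module, for a place $v\mid p$, whose Dieudonn\'e isocrystal is on $C'$ a constant twist of the $v$-adic companion of $\sL$.
\end{thm*}

Condition (1) is automatic for $E=\Q$, so the theorem applies to every local system of \cite[Theorem 8.9]{Kri}. Its point is that $E$ is arbitrary and that the conditions are necessary as well as sufficient. In fact a single correspondence suffices.

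\begin{cor*}[Corollary \ref{cor:core}]
Suppose an admissible $\sL$ is preserved by a correspondence $C\leftarrow Z\to C$ without a core. Then all conclusions of the theorem hold.
\end{cor*}

Compared with \cite[Theorem 10.11]{Kri}, nothing is assumed about traces or versality, and the correspondence need not be \'etale. In exchange one must allow a ramified map $C'\to X$, because of Igusa curves \cite[Example 10.7]{Kri}. We also obtain Conjecture R2 on smooth projective varieties of any dimension when $d(\sL)=1$ (Corollary \ref{cor:higher}).

\begin{rem}
We do not prove Conjecture \ref{conj} when $d(\sL)\ge2$. Our method rests on producing correspondences, and the theorem shows that there are then only finitely many.
\end{rem}

\begin{rem}
The sheaf $\sL^\vee\boxtimes\sL$ occurs in the $H^2$ of Drinfeld's surfaces of shtukas. We use divisors on the surface over $(x,y)$ in place of homomorphisms $A_x\to A_y$ of the missing abelian scheme. When $d(\sL)=1$, such a divisor deforms along a formal curve in $C\times C$, and it forces that curve to be algebraic. This gives both an equivalence relation, whose quotient is $X$, and Hecke correspondences on $X$.
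\end{rem}

\begin{rem}
Several ideas come from elsewhere. Lifting a correspondence by Xia's method \cite{Xia} and then applying Margulis' theorem is the strategy of \cite[Section 10]{Kri}, which builds on \cite{Moc}. Our first divisors are those behind V.~Lafforgue's creation operators \cite{VL18}. Proposition \ref{prop:var} adapts to stacks a theorem of Morrow \cite{Mor}, related to earlier work of Artin, Berthelot--Ogus and de Jong. Proposition \ref{prop:J} is in the spirit of Chai's work on Hecke-stable subvarieties \cite{Cha}. The connectedness argument in Proposition \ref{prop:groupoid} resembles one for genuinely ramified covers \cite{BP}.
\end{rem}

The sections are arranged as follows.
\begin{itemize}
\item Section \ref{sec:d} expresses $d(\sL)$ in terms of slopes.
\item Section \ref{sec:KS} constructs the Barsotti-Tate group and its canonical lift.
\item Section \ref{sec:J} proves (2)$\Rightarrow$(1).
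\item Sections \ref{sec:pic} and \ref{sec:sht} construct and deform divisors on surfaces of shtukas.
\item Section \ref{sec:alg} constructs $X$ and proves (1)$\Rightarrow$(2).
\item Section \ref{sec:Sh} proves (1)$\Leftrightarrow$(3) and produces the abelian scheme.
\end{itemize}

\section{Conventions, Notation, and Terminology}

\begin{enumerate}
\item $W=W(\F)$ and $l\ne p$. We fix a square root of $q$ in $\Ql$.
\item Curves are smooth and geometrically connected unless stated otherwise. A \emph{cover} is a finite surjection of curves. It may include an extension of the finite ground field.
\item $F$-isocrystals, their coefficients and their slopes are as in \cite[Section 5]{Kri}. A \emph{section} of an $F$-isocrystal is always horizontal and fixed by Frobenius.
\item $\mathbb D$ is the contravariant Dieudonn\'e isocrystal. On a curve over a perfect field, it is an anti-equivalence from $p$-divisible groups up to isogeny to $F$-isocrystals with slopes in $[0,1]$; see \cite{dJ} and \cite[Lemma 5.8]{KP}.
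\item By \emph{rigidity} we mean that a homomorphism of $p$-divisible groups, or of local systems, on a connected noetherian $\F_p$-scheme is determined by one fiber.
\item An irreducible local system with finite determinant on a curve is pure of weight 0. Its traces lie in a number field and are integral away from $p$. It has irreducible $l$-adic and crystalline companions for all embeddings of this field \cite{LL,Abe}. Semisimple local systems and semisimple overconvergent $F$-isocrystals are determined by their Frobenius polynomials \cite[A.4.1]{Abe}.
\end{enumerate}

\section{Coefficient objects and trace denominators}\label{sec:d}

From now on $\sL$ is admissible on a complete curve $C/\F_q$. By purity $E$ is totally real. By \cite[1.3.9]{Del80} the geometric monodromy of $\sL$ is Zariski dense in $SL_2$, and this remains true on every cover. Hence the companions of $\sL$ and $\Ad\sL$ stay irreducible on every cover and over $\F$.

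Consider two homomorphisms from a group to $PGL_2$ with dense images. An isomorphism of their adjoint representations is, up to a scalar, conjugation by a unique element of $PGL_2$. If the homomorphisms agree on a normal subgroup with dense image, they are equal, because $PGL_2$ has trivial center. This proves the following.

\begin{lem}\label{lem:ad}
If the adjoints of two admissible local systems become isomorphic over $\F$ on some cover, they are already isomorphic. The isomorphism is unique up to a scalar.
\end{lem}

\begin{lem}\label{lem:d}
\begin{enumerate}
\item The companions of $\Ad\sL$ for distinct embeddings of $E$ remain non-isomorphic on every cover. The field $E$ is unchanged by covers. On some finite \'etale cover, the traces of $\sL$ itself generate $E$.
\item For a place $v\mid p$ of $E$, the $v$-adic companion of $\Ad\sL$ has generic slopes $-\delta_v,0,\delta_v$ with $0\le\delta_v\le1$. If $\delta_v>0$, it descends to an $F$-isocrystal $\cA_v$ with coefficients in $E_v$. The number $d_v=[E_v:\Q_p]\delta_v$ is an integer.
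\item We have $d(\sL)=\sum_vd_v\ge1$. This number is unchanged by covers.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion of (1) follows from Lemma \ref{lem:ad} and implies the second. A companion of $\sL$ with the same adjoint is a quadratic twist of $\sL$. There are finitely many such companions, and we trivialize the twists.

In (2), the bound $\delta_v\le1$ is \cite[Corollaire 2.2]{VL11}. We use the descent criterion \cite[Lemma 7.2]{Kri}: an absolutely irreducible $F$-isocrystal on $C$ with Frobenius polynomials over $E_v$ descends to $E_v$ if the slope 0 has multiplicity one at some point. At a general point, the slope $\delta_v$ part of $\cA_v$ has rank $[E_v:\Q_p]$ as an isocrystal with $\Q_p$-coefficients. The sum $d_v$ of its slopes is therefore an integer.

For (3), write $t_x=1+\alpha_x^2+\alpha_x^{-2}$ and let $\delta_v(x)$ be the largest slope at $x$. Then
\[
\log N\mathfrak d_x/\log q_x=\sum_v[E_v:\Q_p]\,\delta_v(x).
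\]
By Grothendieck's specialization theorem $\delta_v(x)\le\delta_v$, with equality for almost all $x$. If all $\delta_v$ vanished, $\sL$ would have finite monodromy \cite[Lemma 7.3]{Kri}.
\end{proof}

\section{Kodaira-Spencer and canonical lifts}\label{sec:KS}

Let $\cO=\cO_{E_v}$. Given a homomorphism $\cO\to\F$, let $\breve\cO$ be the completed unramified extension with residue field $\F$.

\begin{defn}
Let $T$ be an $\breve\cO$-scheme on which $p$ is nilpotent. A \emph{Barsotti-Tate $\cO$-module} on $T$ is a $p$-divisible group of dimension 1 and height $2[E_v:\Q_p]$, with an action of $\cO$ that induces the structural action on its Lie algebra.
\end{defn}

Over $\F$ such a group is \emph{supersingular} if it is connected. Its deformation space in equal characteristic is $\Def\cong\mathrm{Spf}\,\F[[u]]$ \cite[\S4]{Dri74}. So a Barsotti-Tate $\cO$-module $\sG$ on a curve $X/\F$ gives maps $u_x\colon\hat X_x\to\Def(\sG_x)$.

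Let $T\subset T'$ be an affine square-zero thickening with ideal $I$. The covariant Dieudonn\'e crystal of $\sG/T$, evaluated on $T'$, is locally free of rank 2 over $\cO\otimes\cO_{T'}$. Let $D$ be its largest quotient on which $\cO$ acts through $\cO_{T'}$. By Grothendieck--Messing theory, lifts of $\sG$ correspond to invertible quotients of $D$ lifting $\Lie\sG$. Hence lifts exist and form a torsor under $\Theta_\sG\otimes I$, for a line bundle $\Theta_\sG$.

On a curve we get a Kodaira-Spencer map $KS\colon T_X\to\Theta_\sG$. On $\hat X_x$ it is the derivative of $u_x$ up to a unit. We call $\sG$ \emph{generically versal} if $KS\ne0$, and \emph{everywhere versal} if $KS$ is an isomorphism.

\begin{prop}\label{prop:G}
Suppose $d(\sL)=1$, and let $v$ be the place with $d_v=1$. After replacing $C$ by a finite \'etale cover and then by a Frobenius twist $C^{(p^m)}$, the following hold.
\begin{enumerate}
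\item $q$ is a square and the traces of $\sL$ generate $E$. The sum $\bL=\bigoplus_{\sigma\colon E\to\Ql}\sL^\sigma$ of the companions has a lattice $\Lambda$, over the integers of a finite extension of $\Q_l$, which is constant modulo $l^2$.
\item A constant twist $\cE$ of the $v$-adic companion of $\sL$ has coefficients in $E_v$, and $\cE_\F\cong\mathbb D(\sG)$ for a Barsotti-Tate $\cO$-module $\sG$ on $C_\F$.
\item $\sG$ is generically versal. Its set $\Sigma$ of supersingular points is finite and nonempty.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma \ref{lem:d} gives (1). Enlarge $\F_q$ until $q^{\delta_v/2}$ is an integer, and twist the companion by the constant object with this Frobenius eigenvalue. The generic slopes become $0$ and $\delta_v=1/[E_v:\Q_p]$, so the twist $\cE$ descends to $E_v$.

Now $\cE_\F$ is the Dieudonn\'e isocrystal of a group $\sG$ of the required height and dimension, on which $E_v$ acts up to isogeny. After dividing by the closure of a finite subgroup of the generic fiber, $\cO$ acts on $\sG$. It acts on $\Lie\sG$ through a homomorphism to $\Gamma(C_\F,\cO_C)=\F$, which we use to define $\breve\cO$. The set $\Sigma$ is finite. It is nonempty, since otherwise the slope filtration would make $\cE$ reducible.

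Suppose $KS=0$. Then every $u_x$ is a power series in $t^p$, where $t$ is a parameter at $x$. The scheme $C\times_{C^{(p)}}C$ is a nilpotent thickening of the diagonal, so the identity extends uniquely to a quasi-isogeny between the two pullbacks of $\sG$. This quasi-isogeny is an isomorphism on every completion, hence an isomorphism. By rigidity it is a descent datum, and $\sG$ descends to $C^{(p)}$, as do $\sL$ and $\cE$.

For $s\in\Sigma$ the series $u_s$ is nonzero, and each descent divides its order by $p$. So the process stops. For $\cO=\Z_p$ this is Xia's untwisting \cite[Theorem 6.1]{Xia}.
\end{proof}

For $\cO=\Z_p$ the next result is \cite[Theorem 1.2]{Xia}.

\begin{prop}\label{prop:lift}
Let $\sG$ be everywhere versal on a complete curve $X/\F$. Then $X$ has a smooth proper lift $\tilde X$ over $\breve\cO$ with the following property. Every pair of finite \'etale maps $a,b\colon Z\to X$ with $a^*\sG\cong b^*\sG$ lifts to a pair of finite \'etale maps $\tilde Z\rightrightarrows\tilde X$.
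\end{prop}

\begin{proof}
Let $\varpi$ be a uniformizer and suppose $(X,\sG)$ has been lifted modulo $\varpi^n$. An affine open has a lift modulo $\varpi^{n+1}$, unique up to isomorphism, with automorphism group $T_X$. The lifts of $\sG$ to it form a torsor under $\Theta_\sG$. The group $T_X$ acts on this torsor through $KS$, hence simply transitively.

So the pair lifts locally, uniquely up to unique isomorphism, and the local lifts glue. The resulting formal curve is algebraizable. The two lifts of $Z$ induced by $a$ and $b$ both carry a lift of the everywhere versal group $a^*\sG$. By uniqueness they coincide.
\end{proof}

\section{An invariant function}\label{sec:J}

\begin{prop}\label{prop:J}
If $d(\sL)\ge2$, there is a nonconstant $J\in\F(C)$ with the following property. Whenever $a,b\colon Z\to C_\F$ are finite separable maps with $a^*\Ad\sL\cong b^*\Ad\sL$, we have $J\circ a=J\circ b$.
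\end{prop}

\begin{proof}
Let $\Omega$ be a separable closure of $\F(C)$. A pair $(a,b)$ gives $\F$-automorphisms of $\Omega$: embed $\F(Z)$ in $\Omega$ by means of $a$, and extend $b^*$. Let $\Pi$ be the group generated by all these automorphisms. It contains $\Gal(\Omega/\F(C))$. It suffices to find an element of $\Omega\setminus\F$ with finite $\Pi$-orbit, because some elementary symmetric function of the orbit is then nonconstant.

\emph{Step 1: a Serre--Tate class.} For a connected $p$-divisible group $\sY/\F$, put
\[
\Ext(\sY)=\Ext^1_\Omega(\Q_p/\Z_p,\sY)=\varprojlim H^1_{\rm fppf}(\Omega,\sY[p^n]).
\]
This group is $p$-adically separated, and $\Pi$ acts on it. Since $\sY(\Omega)=0$, the functor $\Ext$ is left exact. For the same reason, an isogeny $\sY'\to\sY$ with kernel $N$ gives an exact sequence
\begin{equation}\label{eq:ext}
0\to\Ext(\sY')\to\Ext(\sY)\to H^1_{\rm fppf}(\Omega,N).
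\end{equation}
In particular $\Ext(\sY)$ is torsion-free.

Let $v$ run over the places with $\delta_v>0$, and enlarge $\F_q$ to contain their residue fields. On a dense open $U\subset C$, the slope filtration of $\cA_v$ has graded pieces $\cA_v^-,\cA_v^0,\cA_v^+$ of rank one over $E_v$. The middle piece is trivial, as $\cA_v$ becomes the adjoint of a filtered object of rank 2 over $\Qp$. The top piece is a constant object tensored with the unit-root object of a character $\chi_v\colon\pi_1(U)\to E_v^\times$.

The quotient $\cA_v/\cA_v^-$ is the Dieudonn\'e isocrystal of a $p$-divisible group on $U$. Over $\Omega$, this group is isogenous to an extension of $E_v/\cO_{E_v}$ by a connected group $\sY_v$ defined over $\F$, of dimension $d_v$ and height $[E_v:\Q_p]$. Restricting to $\Q_p/\Z_p$ gives a class $\xi_v\in\Ext(\sY_v)_\Q$. Put $\sY_0=\prod\sY_v$, which has dimension $d(\sL)$, and $\xi=(\xi_v)$.

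For a pair $(a,b)$, Lemma \ref{lem:ad} gives $a^*\Ad\sL\cong b^*\Ad\sL$ over a finite field, and hence $a^*\cA_v\cong b^*\cA_v$. Consequently, for each $s\in\Pi$,
\[
s\xi=g_s\xi\quad\text{for some }g_s\in\prod E_v^\times .
\]
For $s\in\Gal(\Omega/\F(C))$ we may take $g_s=(\chi_v(s))_v^{\pm1}$, the sign depending only on conventions.

\emph{Step 2: $\xi$ is nonzero in every nonzero quotient of $\sY_0$.} We work up to isogeny. First, $\xi_v\ne0$. Otherwise the splitting, being unique, would descend to $\F(C)$ and extend over $U_\F$. It would give a nonzero map from $\cA_v$ to the trivial object on $U_\F$. This map extends to $C_\F$ \cite{Ked04,Ked07}, contradicting irreducibility.

Next, the characters $\tau\circ\chi_v$, for all $v$ and all $\tau\colon E_v\to\Qp$, are distinct on $\Gal(\Omega/\F(C))$. We use Tsuzuki's theorem \cite{Tsu}: irreducible overconvergent $\Qp$-$F$-isocrystals with isomorphic maximal slope quotients are isomorphic. If two characters agreed, two distinct companions of $\Ad\sL$ would therefore differ by a constant twist. Taking determinants, the twist has order dividing 3. This contradicts Lemma \ref{lem:d}(1).

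By independence of characters, the $g_s$ span $\prod E_v$ over $\Q_p$. The smallest subgroup $\sY_1\subset\sY_0$ with $\xi\in\Ext(\sY_1)_\Q$ is stable under the $g_s$. It is therefore a product of some of the $\sY_v$. As no $\xi_v$ vanishes, $\sY_1=\sY_0$.

\emph{Step 3: a minimal model.} Consider the groups $\sY$ with a quasi-isogeny to $\sY_0$ such that $\xi\in\Ext(\sY)$. View them as lattices in the covariant Dieudonn\'e module of $\sY_0$ with $p$ inverted. By left exactness these lattices are closed under finite intersections.

Suppose there were an infinite chain $M_1\supsetneq M_2\supsetneq\cdots$ of them. Its intersection $M_\infty$ has smaller rank. By Chevalley's lemma, for each $n$ we have $M_i\subset M_\infty+p^nM_1$ when $i$ is large. So the image of $\xi$ in the quotient by $M_\infty[1/p]$ is infinitely divisible by $p$, hence zero. This contradicts Step 2.

Thus there is a unique smallest $\sY$. By uniqueness, each $g_s$ is an automorphism of $\sY$.

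\emph{Step 4: differentials.} Let $N$ be the kernel of Frobenius $\sY^{(1/p)}\to\sY$. Its Lie algebra has dimension $d(\sL)$. By \cite[\S2]{AM}, $H^1_{\rm fppf}(\Omega,N)$ embeds functorially in $\Lie N\otimes_\F\Omega^1_{\Omega^{1/p}/\F}$. An element $\sum e_i\otimes\theta_i$ of the image satisfies
\[
\sum e_i^{[p]}\otimes\theta_i^{(p)}=\sum e_i\otimes\mathcal C\theta_i .
\]
Here $\mathcal C$ is the Cartier operator, and $\theta\mapsto\theta^{(p)}$ is transport along the isomorphism $\Omega^{1/p}\cong\Omega$.

Write the image of $\xi$ in this form, with the $e_i$ independent and the $\theta_i$ independent. The equation shows that the $e_i$ span $\Lie N'$ for a subgroup $N'\subset N$. The image of $\xi$ in $H^1_{\rm fppf}(\Omega,N/N')$ vanishes. By \eqref{eq:ext} and minimality, $N'=N$.

So the $\theta_i$ span a space of dimension $d(\sL)\ge2$. An element $s\in\Pi$ acts on this space by the transpose of the matrix of $g_s$ on $\Lie N$. Only finitely many matrices occur, since $\mathrm{End}(\sY)/p$ is finite. Hence $(\theta_1/\theta_2)^p\in\Omega\setminus\F$ has a finite orbit.
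\end{proof}

\section{Line bundles on families of surfaces}\label{sec:pic}

Let $B$ be a smooth variety over $\F_q$ or $\F$. Let $f\colon\cS\to B$ be smooth and proper of relative dimension 2, where $\cS$ is an algebraic stack with finite diagonal. The results of this section are known for schemes, but compactified spaces of shtukas are stacks. Their cohomology is defined by descent from smooth affine charts.

The sheaf $\cR_l=R^2f_*\Ql(1)$ is lisse and commutes with base change \cite[Appendice A]{LL}. For its crystalline analogue, let $A$ be a smooth formal lift of an affine open of $B$, or the lift $W[[t]]$ of an arc $\Spec\F[[t]]\to B$. The complex $R\Gamma_{\rm crys}(\cS/A)$ has finitely generated cohomology groups, because modulo $p$ it computes the de Rham cohomology of a proper stack. It commutes with base change of finite Tor-dimension, and Frobenius is an isogeny in each degree \cite[\S2]{KuP}. The Gauss--Manin connection makes the groups projective once $p$ is inverted.

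Thus the twisted groups $H^2_{\rm crys}[1/p](1)$ form an $F$-isocrystal $\cR_p$ on $B$, compatible with base change to points, curves and arcs. Line bundles have Chern classes $c_l$ and $c_p$, which are sections of $\cR_l$ and $\cR_p$. Their intersection numbers are constant in families. We write $\Pic[1/p]$ for the image of $\Pic\otimes\Z[1/p]$ in $\Pic_\Q$.

Every fiber over a perfect field receives a generically finite surjection from a smooth projective surface, possibly disconnected. To see this, take a finite cover by a scheme \cite[Theorem 2.7]{EHKV}, then apply Chow's lemma and resolve singularities.

\begin{lem}\label{lem:inj}
Let $u\in B(\F)$ and let $Y\to\cS_u$ be such a surjection. Pullback to $Y$ is injective on $\Pic(\cS_u)_\Q$ and on $\cR_{p,u}$. Moreover:
\begin{enumerate}
\item $c_l$ is injective on $\Pic(\cS_u)_\Q$, and the Hodge index theorem holds on each component of $\cS_u$;
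\item a subset of $\Pic(\cS_u)[1/p]$ on which $c_p$ is bounded lies in a finitely generated group.
\end{enumerate}
\end{lem}

\begin{proof}
The map is finite and flat over an open $V\subset\cS_u$ whose complement $Z$ has codimension 2. Since $\Pic(\cS_u)=\Pic(V)$, the norm gives injectivity on $\Pic_\Q$.

Finite flat maps of smooth schemes have traces on de Rham--Witt complexes, compatible with smooth base change \cite[II]{Gro}. So pullback is injective on $H^2_{\rm crys}(V/W)[1/p]$. It remains to see that crystalline cohomology with supports in $Z$ vanishes in degrees at most 2. This can be checked on a lifted smooth chart in which $Z$ is cut out by two coordinates $t_1,t_2$. There it is computed by the de Rham complex of the $p$-adic completion of $\bigoplus_{i,j\ge1}\cO_{\tilde Z}\,t_1^{-i}t_2^{-j}$, placed so as to start in degree 2. The operator $\partial/\partial t_1$ is injective on this module, which proves the vanishing.

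Over $\F$ we have $\Pic(Y)_\Q=NS(Y)_\Q$, and (1) follows. In (2), the intersection numbers with a basis of $NS(Y)$ lie in $\Z[1/p]$ and are $p$-adically bounded.
\end{proof}

\begin{prop}\label{prop:var}
Let $\cT$ be the pullback of $\cS$ along an arc $\gamma\colon\Spec\F[[t]]\to B$, and let $z$ be a line bundle on the special fiber $\cT_0$. If $c_p(z)$ extends to a section of $\gamma^*\cR_p$, then $p^mz$ extends to $\cT$ for some $m$.
\end{prop}

\begin{proof}
Put $H^i=H^i_{\rm crys}(\cT/W[[t]])$, with the Frobenius lift $t\mapsto t^p$. There is an exact sequence
\[
0\to H^1dt/\nabla H^1\to H^2_{\rm crys}(\cT/W)\to(H^2)^{\nabla=0}\to0 .
\]
On $H^1dt$ the operator $F/p$ is $t^{p-1}F_{H^1}$, which is $t$-adically topologically nilpotent. So $F-p$ is surjective on the left-hand term after inverting $p$. The given section therefore lifts to a class in $H^2_{\rm crys}(\cT/W)[1/p]$ on which $F=p$.

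For regular $\F_p$-schemes, $R\Gamma_{\rm fppf}(-,\Z_p(1))$ is functorially the fiber of $F/p-1$ on the first Nygaard piece of crystalline cohomology (\cite[I.5.7]{Ill}, \cite[\S7.3]{BL}). That piece differs from crystalline cohomology by $R\Gamma(-,\cO)$, which is killed by $p$. By descent the same holds for $\cT$ and $\cT_0$. Hence our class comes from $H^2(\cT,\Z_p(1))[1/p]$.

The restriction of this last class to $\cT_0$ is $c_1(z)$. Indeed $F-p$ is surjective on $H^1_{\rm crys}(\cT_0/W)[1/p]$, as $\F$ is algebraically closed, so $H^2(\cT_0,\Z_p(1))[1/p]$ injects into crystalline cohomology. Thus $c_1(p^mz)$ lifts to $H^2(\cT,\Z_p(1))$ for some $m$.

Let $\cT_n\subset\cT$ be defined by $t^{n+1}=0$. The complex $\Z_p(1)[1]$ is the derived $p$-completion of $\mathbb G_m$, and the sheaf $1+t\cO_{\cT_n}$ is killed by a power of $p$. So restriction from $\cT_n$ to $\cT_0$ has the same fiber for $R\Gamma(-,\mathbb G_m)$ as for $R\Gamma(-,\Z_p(1))[1]$. Taking the derived limit over $n$, we see that $p^mz$ lifts compatibly to all $\cT_n$. Grothendieck's existence theorem for proper stacks \cite{Ols} finishes the proof.
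\end{proof}

\section{Shtukas}\label{sec:sht}

In this section and the next we assume $d(\sL)=1$ and the conclusions of Proposition \ref{prop:G}. Put $B=C\times C$, with generic point $\eta$. Let $\Delta_n\subset B$ be the graph of the $q^n$-Frobenius.

A shtuka of rank 2 is a diagram $P\hookrightarrow P'\hookleftarrow{}^\tau P$ of rank 2 bundles on $C$, where $\tau$ is the Frobenius of the base. The two cokernels are line bundles on the graphs of two points of $C$. Let $\Sht\to B$ be the stack of shtukas, modulo tensoring with a fixed line bundle of degree one. It is a smooth Deligne--Mumford stack of relative dimension 2. It is an increasing union of open truncations $S$ of finite type, and we put
\[
\bH=\varinjlim_S R^2(S\to B)_!\,\Ql(1).
\]

\begin{thm}[Drinfeld, L.~Lafforgue, V.~Lafforgue--Zhu]\label{thm:sht}
Let $\pi$ run over the finitely many unramified cuspidal representations of $GL_2$ whose central character is trivial on the fixed line bundle. Let $\sL_\pi$ be the corresponding local systems.
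\begin{enumerate}
\item Each large truncation $S$ is the complement of a relative normal crossings divisor in a stack $\overline S$ with finite diagonal, smooth and proper over $B$. In particular $\bH$ is ind-lisse.
\item $\bH$ has a finite Hecke-stable filtration with graded pieces of two kinds. Those of the first kind have only rank one constituents. The sum of the others has semisimplification $\bigoplus_\pi\sL_\pi^\vee\boxtimes\sL_\pi$, with the Hecke algebra acting on each summand through $\pi$.
\item The $\pi$-eigensheaf of $\bH$ is $\sL_\pi^\vee\boxtimes\sL_\pi$.
\end{enumerate}
\end{thm}

For (1) and (2) see \cite{Dri89} and \cite[Chapters III and VI]{LL}. For (3) see \cite[Corollaire 2.1]{LZ}, which builds on \cite{VL18}. Note that $S_{\bar\eta}$ is dense in $\Sht_{\bar\eta}$: its complement consists of reducible shtukas, which lie on curves, the horocycles.

Put
\[
\sV=\bigoplus_\sigma\underline{\Hom}(p_1^*\sL^\sigma,p_2^*\sL^\sigma),\qquad
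\cN=\underline{\Hom}_{E_v}(p_2^*\cE,p_1^*\cE).
\]
We regard $\cN$ as an $F$-isocrystal with $\Q_p$-coefficients. It is irreducible, since over $\Qp$ it is a sum of distinct, Galois conjugate, irreducible objects.

\begin{prop}\label{prop:special}
There are a family $\cS\to B$ as in Section \ref{sec:pic}, an embedding $\sV\subset\cR_l$, and a subobject $\cN'\oplus\mathcal I\subset\cR_p$ with the following properties.
\begin{enumerate}
\item $\cN'$ is zero or isomorphic to $\cN$, and $\mathcal I$ is a direct sum of isoclinic objects.
\item For every $n\ge0$ there are a complete curve $Z$ covering $(\Delta_n)_\F$ and a class $z_n\in\Pic(\cS_Z)_\Q$ such that $c_l(z_n)$ lies in $\sV$, every $\sigma$-component of $c_l(z_n)$ is nonzero, and $c_p(z_n)$ lies in $\cN'\oplus\mathcal I$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: divisors.} Let $x$ be a geometric generic point of $C$. In $\Sht_{(x,x)}$ consider the locus where $P$ and ${}^\tau P$ coincide inside $P'$. On this locus $P$ descends to $\F_q$, and $P'$ is given by a line in $P_x$. So the locus is a disjoint union of proper curves
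\[
D_P=[\mathbb P(P_x)/\mathrm{Aut}(P)],
\]
indexed by bundles over $\F_q$ modulo the fixed line bundle.

The locus is cut out by the map of line bundles ${}^\tau P/P'(-x)\to P'/P$. On $\mathbb P(P_x)$ these line bundles have degrees $1$ and $-1$. Thus $D_P^2=-2/|\mathrm{Aut}(P)|$. Hecke correspondences are \'etale and preserve the locus. So $g\mapsto D(g)=\sum g(P)D_P$ is Hecke equivariant on functions of finite support.

Let $f$ be an $E$-valued cuspidal eigenform attached to $\sL$; it exists because $q$ is a square. Its conjugate $f^\sigma$ is attached to $\sL^\sigma$. Since $E$ is totally real, $D(f^\sigma)^2\ne0$. The class of $D(f^\sigma)$ therefore lies in the stalk of the eigensheaf $\bH^\sigma\cong(\sL^\sigma)^\vee\boxtimes\sL^\sigma$, and it has nonzero image in the ordinary cohomology of large truncations. The divisor $D_0=\sum_\sigma D(f^\sigma)$ has rational coefficients.

Partial Frobenius sends a shtuka to the diagram $P'\hookleftarrow{}^\tau P\hookrightarrow{}^\tau P'$. When its two points are distinct, this diagram is again equivalent to a shtuka. Label the factors of $B$ so that the second point moves. Iterating, we get a Hecke equivariant universal homeomorphism from $\Sht_{(x,x)}$ to the geometric generic fiber over $\Delta_n$. It identifies $\Q$-divisors and $l$-adic cohomology. So it carries $D_0$ to a divisor $D_n$ whose class lies in $\bigoplus\bH^\sigma$, with all components nonzero.

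\emph{Step 2: $l$-adic classes.} Choose $S$ so large that its compactly supported cohomology maps onto a subsheaf of $\bH$ containing $\bigoplus\bH^\sigma$. Put $\cS=\overline S$. Let $\cR_{\rm alg}\subset\cR_l$ be spanned by the divisors of $\cS_{\bar\eta}$. It has finite monodromy, and by the Hodge index theorem $\cR_l=\cR_{\rm alg}\oplus\cR_{\rm tr}$ orthogonally.

Let $\bH_{\rm gen}$ be the colimit of $H^2(-,\Ql(1))$ over the dense opens of $\Sht_{\bar\eta}$. It is a Hecke module. Restriction embeds $\cR_{\rm tr}$ in $\bH_{\rm gen}$. As $\cR_{\rm tr}$ is orthogonal to the boundary, it lies in the image of $\bH\to\bH_{\rm gen}$.

By Step 1, the irreducible sheaf $\bH^\sigma$ injects into the ordinary cohomology of a large truncation. The kernel of the further map to $\bH_{\rm gen}$ is spanned by divisors and has finite monodromy. So $\bH^\sigma$ injects into $\bH_{\rm gen}$. By the choice of $S$ this gives $\sV\subset\cR_{\rm tr}$.

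Take the closure of $D_n\cap S$ in the fiber of $\cS$, and subtract its orthogonal projection to $\cR_{\rm alg}$. That projection is the class of a $\Q$-divisor, because intersection numbers are rational. The result $z_n$ has class in $\sV$, with all components nonzero. By regularity it extends over a complete curve covering $\Delta_n$.

\emph{Step 3: crystalline classes.} Choose a Hecke operator $h$ with rational coefficients that acts by 1 on the $f^\sigma$ and by 0 on all other $\pi$. Over the perfect closure of $\eta$, choose a smooth projective surface $Y$ with a generically finite surjection $r\colon Y\to\cS_\eta$ of constant degree. On dense opens, $r^*hr_*/\deg r$ is a correspondence. Let $\theta$ be its closure in $Y\times Y$. Base change by a power of the Frobenius of $B$ affects none of the above. After such a base change, $Y$, $r$ and $\theta$ spread out over a dense open $U\subset B$, with $Y\to U$ smooth and projective.

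Let $\mathcal K_l$ be the generalized 1-eigenspace of $\theta$ on $R^2(Y\to U)_*\Ql(1)$. Modulo divisor classes, $r_*$ embeds it in the generalized 1-eigenspace of $h$ on the image of $\bH$ in $\bH_{\rm gen}$. Also $(\theta-1)r^*\sV$ consists of divisor classes, hence is zero. By Theorem \ref{thm:sht}(2), the constituents of $\mathcal K_l$ are the summands of $\sV$, once each, and sheaves with finite geometric monodromy.

Let $\mathcal K_p$ be the corresponding crystalline eigenspace. It is overconvergent \cite{Laz}. Algebraic correspondences have the same characteristic polynomials in $l$-adic and crystalline cohomology \cite[Theorem 2]{KM}. So $\mathcal K_p$ and $\mathcal K_l$ have the same Frobenius polynomials, and over $\Qp$ the constituents of $\mathcal K_p$ are the companions of those of $\mathcal K_l$. Sheaves with finite geometric monodromy have isoclinic companions. The companions of $\sV$ above $v$ make up $\cN$. Those above the other places are unit-root, \emph{because $d(\sL)=1$}.

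Pure overconvergent $F$-isocrystals are geometrically semisimple \cite[4.3.1]{AC}. Hence non-isomorphic irreducible ones of the same weight have no nontrivial extensions. It follows that $\mathcal K_p$ is the direct sum of $\cN|_U$ and isoclinic objects.

By Lemma \ref{lem:inj}, $r^*$ is injective on $\cR_p|_U$. It is a map of overconvergent objects \cite{Ked04}. Subobjects and morphisms of overconvergent objects extend from $U$ to $B$ \cite[5.2.1, 5.3.1]{Ked07}. So the preimage of $\mathcal K_p$ extends to a subobject $\cN'\oplus\mathcal I$ as in (1). Here we use that a generically isoclinic object is isoclinic.

There is an $n_0$ such that $\Delta_n$ meets $U$ for all $n\ge n_0$. At a closed point $u$ of the intersection, $\theta r^*z_n=r^*z_n$ in $l$-adic cohomology. The equality then holds in $NS(Y_u)_\Q$, and so in crystalline cohomology. Hence $c_p(z_n)$ lies in $\cN'\oplus\mathcal I$ at one point, and therefore everywhere.

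Finally, pull back $\cS$ along the map $\mathrm{id}\times\mathrm{Frob}^{n_0}$ of $B$. This preserves $\sV$ and $\cN$ up to isomorphism and turns $\Delta_{n_0+n}$ into $\Delta_n$.
\end{proof}

\section{Algebraization}\label{sec:alg}

In this section everything is over $\F$. Call $z\in\Pic(\cS_{(x,y)})_\Q$ \emph{special} if $c_l(z)\in\sV$ and $c_p(z)\in\cN'\oplus\mathcal I$. A class over a curve that is special at one point is special at every point. The $\cN'$-component of $c_p(z)$ and the class $c_l(z)$ give
\[
\varphi(z)\in\Hom_\cO(\sG_x,\sG_y)\otimes\Q,\qquad\psi(z)\colon\bL_x\to\bL_y .
\]
By Lemma \ref{lem:inj}, $\psi(z)$ determines $z$.

\begin{lem}\label{lem:prop}
Let $z\ne0$ be special at $u$. Let $\gamma\colon\Spec\F[[t]]\to B$ be a nonconstant arc centered at $u$ along which $\varphi(z)$ extends. Then there are a complete curve $Z\to B$, a point $\zeta\in Z$ whose germ has the same image as $\gamma$, and a class in $\Pic(\cS_Z)_\Q$ with value $z$ at $\zeta$. If $z\in\Pic[1/p]$, this class can be taken in $\Pic[1/p]$.

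Moreover, $\varphi(z)\ne0$ for every nonzero special $z$.
\end{lem}

\begin{proof}
We may assume that $z$ is a line bundle. The $\mathcal I$-component of $c_p(z)$ lies in the unit-root summand, which is trivial over $\F[[t]]$. So $c_p(z)$ extends along $\gamma$. By Proposition \ref{prop:var} some $p^mz$ extends along $\gamma$, and hence over a finitely generated subalgebra $A\subset\F[[t]]$.

The $l$-adic class of the extension is a nonzero section of $\sV$ on $\Spec A$. By monodromy, $\Spec A$ dominates neither $B$ nor a fiber of a projection. So it dominates an integral curve that is finite over both factors. Enlarging $A$, we may assume that $\Spec A$ maps to the normalization of that curve. Choose an integral curve in $\Spec A$ through the point $t=0$ that dominates this normalization. Let $Z$ be its smooth complete model. The line bundle extends over $Z$ because $\cS_Z$ is regular.

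If $\varphi(z)=0$, we could take $\gamma$ inside a fiber of a projection. We have just seen that this is impossible.
\end{proof}

Scale $z_0$ so that it is a line bundle. By irreducibility, $\varphi(z_0)$ and the components of $\psi(z_0)$ are scalars, and we know that they are nonzero. Rescaling the identifications of $\cN'$ and $\sV$, we may assume $\varphi(z_0)=1$ and $\psi(z_0)=1$.

\begin{defn}
A \emph{match} is a quadruple $\xi=(x,y,\varphi,\psi)$, where $\varphi\colon\sG_x\to\sG_y$ is an isomorphism of $\cO$-modules and $\psi\colon\bL_x\to\bL_y$ is an isomorphism respecting the summands $\sL^\sigma$. Its \emph{formal leaf} is
\[
\mathfrak F_\xi=\hat C_x\times_{\Def(\sG_x)}\hat C_y ,
\]
formed by means of $\varphi$. A \emph{path} is a complete curve $Z$ with nonconstant maps $a,b\colon Z\to C$ and such isomorphisms $a^*\sG\cong b^*\sG$ and $a^*\bL\cong b^*\bL$. We write $|Z|$ for its set of matches.
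\end{defn}

The formal leaf is the locus on which $\varphi$ extends to an isomorphism. Since $KS\ne0$, it is finite, flat and generically \'etale over each factor. In particular it is reduced. Each point of a path gives a match $\xi$ and a branch of $\mathfrak F_\xi$. We record two facts.
\begin{itemize}
\item[(A)] Two paths that give the same match and the same branch have the same set of matches. Indeed, they have a common cover with a point above both given points, and rigidity applies.
\item[(B)] If $\xi$ comes from a special class $z$, then every branch of $\mathfrak F_\xi$ is given by a path on which $z$ extends.
\end{itemize}
For (B), apply Lemma \ref{lem:prop} to the branch. The extended class gives a quasi-homomorphism $a^*\sG\to b^*\sG$. By rigidity it is an isomorphism on the germ at $\zeta$, hence at the generic point. By flatness of the $\sG[p^n]$ it is then an isomorphism everywhere.

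Let $\cP$ be the set of matches that can be reached from the diagonal path by a finite chain of paths, consecutive paths sharing a match.

\begin{prop}\label{prop:finite}
Every match in $\cP$ comes from a special class. Only finitely many lie over each point of $B$, and only finitely many sets $|Z|$ are contained in $\cP$.
\end{prop}

\begin{proof}
The unit-root summand of $\mathcal I$ is a $p$-adic local system on $B$. Fix a lattice in it that contains the component of $c_p(z_0)$. By (A), (B) and induction along a chain, each $\xi\in\cP$ comes from a special class $z$ such that
\begin{itemize}
\item $z\in\Pic[1/p]$ and $z^2=z_0^2$, and
\item the $\mathcal I$-component of $c_p(z)$ lies in the lattice.
\end{itemize}
Fix $u\in B(\F)$. Since $\varphi(z)$ is an isomorphism, the classes $c_p(z)$ over $u$ form a bounded set. By Lemma \ref{lem:inj}(2), these $z$ lie in a finitely generated group.

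Each component of $\cS_{\bar\eta}$ carries a divisor of positive square, for instance the pushforward of an ample divisor from $Y$. Specializing gives such a divisor on each component of $\cS_u$. Its class has finite monodromy orbit, so it is orthogonal to $\sV$. By the Hodge index theorem the intersection form is negative definite on special classes. As $z^2$ is fixed, there are finitely many $z$ over $u$.

Every path has a point over the finite set $\Sigma\times\Sigma$, and each formal leaf has finitely many branches. The last assertion now follows from (A).
\end{proof}

\begin{prop}\label{prop:groupoid}
$\cP$ is closed under inverses and composition.
\end{prop}

\begin{proof}
Transposing a chain of paths gives a chain of paths, which settles inverses.

Let $Z_0,\dots,Z_k$ be paths representing all the sets $|Z|\subset\cP$, with $Z_0=C$ the diagonal. We may order them so that each $Z_i$ with $i>0$ shares a match with an earlier one. View each $Z_i$ over $C$ by its first map. Let $Z'$ be any path in $\cP$, viewed over $C$ by its second map. Choose a cover $T\to C$ with normal function field extension that dominates $Z'$ and all the $Z_i$. Its automorphism group $G$ is transitive on fibers.

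Let $I$ be the set of functions $T(\F)\to\cP$ induced by $C$-morphisms $T\to Z_i$. Join two elements of $I$ when they agree at some point. We claim that this graph is connected. The group $G$ acts on it and fixes the element $s_0$ given by $Z_0$. So $G$ preserves the component of $s_0$. Suppose $s\colon T\to Z_i$ lies in that component and $Z_j$ shares a match $\xi$ with $Z_i$. For any $s'\colon T\to Z_j$, choose $t,t'$ with $s(t)=\xi=s'(t')$. Then $t'=gt$ for some $g\in G$. So $s'\circ g$ is joined to $s$, and $s'$ lies in the component too. The claim follows by induction.

For $s\in I$, composing the pullback of $Z'$ with $s$ gives a path with underlying curve $T$. For $s=s_0$ this path lies in $\cP$. Paths attached to joined elements share a match. So all of them lie in $\cP$. Together they contain every composite of a match of $Z'$ with a match of $\cP$.
\end{proof}

\begin{thm}\label{thm:quot}
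There is a cover $\pi\colon C_\F\to X$ along which $\sG$ and $\sL$ descend, say to $\sG_X$ and $\sM$, such that $\sG_X$ is everywhere versal.
\end{thm}

\begin{proof}
By induction along chains, the isomorphism $\psi$ of a match in $\cP$ preserves $\Lambda$ and is the identity modulo $l^2$. The matches in $\cP$ over $(x,x)$ form a finite group. The congruence subgroup of level $l^2$ is torsion-free, so they all have $\psi=1$. Since $\psi(z)$ determines $z$, this group is trivial.

Thus $\cP$ maps injectively to $B(\F)$. Its image is the set of points of a reduced closed curve $R$. If $\xi\in\cP$ lies over $u$, then $\hat R_u$ and $\mathfrak F_\xi$ are reduced and have the same branches by (B). Hence
\begin{equation}\label{eq:R}
\hat R_u=\mathfrak F_\xi .
\end{equation}
So both maps $R\to C$ are finite, flat and generically \'etale, and $R\times_CR$ is reduced. By Proposition \ref{prop:groupoid}, $R$ is an equivalence relation. By \cite[V.4.1]{SGA3} there is a finite flat quotient $\pi\colon C\to X$ with $R=C\times_XC$. Regularity descends along $\pi$, so $X$ is a complete curve.

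The isomorphisms $\varphi$ on $\coprod Z_i$ descend to $R$. Indeed, on each $\sG[p^n]$ they are given locally by matrices of functions, and by \eqref{eq:R} these functions lie in the completed local rings of $R$. The isomorphisms $\psi$ descend because they agree at all points above a given point of $R$. Both satisfy the cocycle condition at closed points, hence everywhere by rigidity. Flat descent gives $\sG_X$ and $\sM$.

Finally, apply \eqref{eq:R} at $(x,x)$ and compare degrees over $\hat C_x$. We find that $\hat C_x\to\hat X_{\pi(x)}$ and $\hat C_x\to\Def(\sG_x)$ have the same degree. So $\hat X_{\pi(x)}\to\Def(\sG_x)$ has degree one.
\end{proof}

\begin{rem}
The divisor on which $\sG$ fails to be versal, considered in \cite[Remark 8.10]{Kri}, is therefore the ramification divisor of $\pi$.
\end{rem}

\begin{prop}\label{prop:hecke}
\begin{enumerate}
\item Infinitely many integral curves in $B$, separable over both factors, are images of paths.
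\item There are finite \'etale maps $a,b\colon Z\to X$ with $a^*\sG_X\cong b^*\sG_X$, an isomorphism $\psi$ between the projectivizations of $a^*\sM$ and $b^*\sM$, and a point $\zeta$ such that $a(\zeta)=b(\zeta)$ and $\psi_\zeta$ has infinite order.
\end{enumerate}
\end{prop}

\begin{proof}
By Chebotarev's theorem, choose $x\in C(\F_{q^n})$ whose Frobenius $\mathrm{Fr}$ has distinct eigenvalues on $\sL_x$. The point $(x,x)$ lies on $\Delta_0$ and on $\Delta_n$. By irreducibility, each component of $\psi(z_n)$ is a nonzero multiple of the Frobenius isomorphism. So its value over $(x,x)$ is $c_\sigma\mathrm{Fr}^{\pm1}$ with $c_\sigma\ne0$.

Consider $z=z_0+p^jz_n$ at $(x,x)$. For all large $j$, both $\varphi(z)=1+p^j\varphi(z_n)$ and $\psi(z)$ are automorphisms. The ratio of the eigenvalues of $\psi(z)$ on $\sL_x$ is a nonconstant M\"obius function of $p^j$, with values in a fixed finite extension of $\Q_l$. For large $j$ we therefore obtain infinitely many elements of $PGL(\sL_x)$, all of infinite order.

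By (B), each of these matches lies on a path. Its image is separable over both factors, since formal leaves are generically \'etale. By Lemma \ref{lem:ad}, the image curve and a branch at $(x,x)$ determine the element of $PGL(\sL_x)$. This proves (1).

Take one such path $T$, and let $T_0$ be the normalization of its image in $X\times X$. As $\sG_X$ is everywhere versal, its formal leaves are graphs of isomorphisms. So both maps $T_0\to X$ are \'etale. Let $T\to Z\to T_0$ be the intermediate cover whose function field is the field of definition of $\varphi$ over $\F(T_0)$. At each point of $T$, the isomorphism $\varphi$ is defined over the formal leaf, that is, over the completed local ring of $T_0$. Hence $Z\to T_0$ is \'etale. The projectivization of $\psi$ on $\sM$ descends to $Z$ by Lemma \ref{lem:ad}. This proves (2).
\end{proof}

\section{Application to Shimura Curves}\label{sec:Sh}

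We use Margulis' theorems in the following form; see \cite[Chapters VII and IX]{Mar} and \cite{AB}.

\begin{thm}[Margulis]\label{thm:mar}
Let $\Gamma\subset PSL_2(\mathbb R)$ be a lattice, and let $\Gamma'\supset\Gamma$ be a dense subgroup that commensurates it. Then $\Gamma$ is arithmetic. Let $k$ be a local field of characteristic 0, and let $\Gamma'\to PGL_2(k)$ be a homomorphism under which $\Gamma$ has unbounded, Zariski dense image. Then it extends continuously to $PSL_2(\mathbb R)$.
\end{thm}

\begin{prop}\label{prop:pair}
The pair $(X,\sM)$ of Theorem \ref{thm:quot} is a Shimura pair.
\end{prop}

\begin{proof}
The curve $X$ is hyperbolic, since $\sM$ has dense monodromy. Lift it, together with the correspondence of Proposition \ref{prop:hecke}(2), by Proposition \ref{prop:lift}. Identify an algebraic closure of $\breve\cO[1/p]$ with $\mathbb C$ and write $\tilde X(\mathbb C)=\Gamma\backslash\mathbb H$. The specialization map $\Gamma\to\pi_1(X)$ has dense image. So $\sM$ gives a Zariski dense homomorphism $\bar\rho\colon\Gamma\to PGL_2(\Ql)$.

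We have $a\ne b$, because $\psi_\zeta\ne1$. The equalizer of the two lifted maps is therefore a horizontal Cartier divisor. It has a $\mathbb C$-point specializing to $\zeta$. At this point, $b\circ a^{-1}$ lifts to an element $g\in PSL_2(\mathbb R)$ that fixes a point of $\mathbb H$ and commensurates $\Gamma$. For $\gamma$ in a subgroup of finite index,
\[
\bar\rho(g\gamma g^{-1})=\psi_\zeta\,\bar\rho(\gamma)\,\psi_\zeta^{-1}.
\]
Each element of $\Gamma'=\langle\Gamma,g\rangle$ then satisfies such a relation for a unique element of $PGL_2(\Ql)$. This extends $\bar\rho$ to a homomorphism on $\Gamma'$ with $\bar\rho(g)=\psi_\zeta$. So $g$ is elliptic of infinite order, and $\Gamma'$ is not discrete. As it contains a lattice, it is dense. Thus $\Gamma$ is arithmetic.

The image of $\Gamma'$ is defined over a finitely generated field. The image of $\Gamma$ is Zariski dense, so it contains an element whose eigenvalue ratio is not a root of unity. By \cite[Lemma 4.1]{Tit}, there is an embedding into a local field $k$ in which this ratio has absolute value different from 1. Theorem \ref{thm:mar} gives a nontrivial continuous homomorphism $PSL_2(\mathbb R)\to PGL_2(k)$. So $k$ is archimedean, and over $\mathbb C$ this homomorphism is conjugate to the inclusion. Finally, extend the embedding to an isomorphism $\Ql\cong\mathbb C$.
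\end{proof}

We now drop the assumption $d(\sL)=1$.

\begin{prop}\label{prop:av}
Suppose $\sL$ is admissible and becomes, on a connected finite \'etale cover $C'$ of $C_\F$, the pullback of $\sM$ for a Shimura pair $(X,\sM)$. Then $E_\Gamma\cong E$, we have $d(\sL)=1$, and Conjecture \ref{conj} holds for $\sL$.
\end{prop}

\begin{proof}
\emph{Step 1: an abelian scheme in characteristic 0.} We use Shimura's construction; compare \cite[\S6]{Del71}. The local system $\sM$ gives a lift $\rho\colon\Gamma\to SL_2(\mathbb R)$ of the inclusion. By \cite{Tak}, its traces are integers of a totally real field $E_1\supset E_\Gamma$ which they generate, and $\rho(\Gamma)$ spans an order in a quaternion algebra $D/E_1$. This algebra is split exactly at the real places that restrict to the identity on $E_\Gamma$. At those places, the conjugate of $\rho$ is $\rho$ times a sign character.

Choose a CM quadratic extension $K/E_1$ in which no place above $p$ splits, and no place ramified in $D$ splits. Then $K$ embeds in $D$. View $D$ as a left $K$-vector space, with $\Gamma$ acting on the right. The reduced norm is a $\Gamma$-invariant hermitian form, of signature $(1,1)$ at the split real places and definite at the others.

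At the split places take the standard variation of Hodge structure on $\mathbb H$. At each other place put one eigenspace of $K$ in type $(1,0)$ and its conjugate in type $(0,1)$. The trace of a suitable imaginary multiple of the hermitian form is a polarization. We obtain an abelian scheme $A$ on $\tilde X_{\mathbb C}$, on which $K$ acts up to isogeny. After enlarging $\Phi$, these are defined over $\tilde X_\Phi$.

The $R^1$ of $A$ is a sum $\bigoplus_{\tau\colon K\to\Ql}\sW_\tau$ of local systems of rank 2. One of them, $\sW=\sW_{\tau_0}$, is geometrically isomorphic to $\sM$.

\emph{Step 2: good reduction.} The local system $\sM$ extends to $\tilde X$, and $\sW\cong\sM\otimes\chi$ for a character $\chi$ of $\Gal(\overline\Phi/\Phi)$. The inertia group $I$ at the generic point of $X\subset\tilde X$ surjects onto this Galois group and acts quasi-unipotently. So $\chi$ has finite order. After enlarging $\Phi$, the group $I$ acts trivially on $\sW$.

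In a semistable reduction of $A$, the rational character group of the torus is a $K$-vector space. Its dimension is the rank of the monodromy operator on any $\sW_\tau$, which is zero. So $A$ has potentially good reduction, and $I$ acts by $K$-linear automorphisms of the reduction. A nonzero $K$-linear endomorphism of an abelian variety is nonzero on every $\tau$-component. Hence $I$ acts trivially.

Thus $A$ extends to an open subset of $\tilde X$ meeting $X$. By purity the $\sW_\tau$ extend to $\tilde X$, so their monodromy factors through $\pi_1(X)$. Descend the reduction of $A$, its $K$-action and the maps from $C'$ to a finite field. The $\sW_\tau$ are then companions of one another. On a dense open of $C'$, the local system $\sW$ is the twist of $\sL$ by a constant character, with Frobenius eigenvalue $\beta$, say.

\emph{Step 3: the field and the invariant.} Consider when $\Ad\sW_\tau$ and $\Ad\sW_{\tau'}$ are geometrically isomorphic. Over $\mathbb C$ this happens exactly when $\tau$ and $\tau'$ agree on $E_\Gamma$. By Lemmas \ref{lem:ad} and \ref{lem:d}, it also happens exactly when they agree on $\tau_0^{-1}(E)$. So $\tau_0(E_\Gamma)=E$.

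Lift a general point of $X$ to $\tilde X$, and let $H$ be the filtered isocrystal of the fiber of $A$. Then $\underline{\mathrm{End}}_K(H)$ is weakly admissible. Its positive Hodge slopes sum to $[K:E_\Gamma]$, the number of embeddings with Hodge numbers $(1,1)$. Its positive Newton slopes sum to $[K:E_\Gamma]\,d(\sL)$. The Newton polygon lies above the Hodge polygon, with the same endpoints. So $d(\sL)\le1$.

\emph{Step 4: the twist.} The determinant $b_x\in K$ of Frobenius on $\sW$ at a closed point satisfies $b_x\bar b_x=q_x^2$. Every place of $K$ above $p$ is fixed by complex conjugation. So $b_x/q_x$ has absolute value one at every place, and is a root of unity. Hence $\beta/\sqrt q$ is a root of unity, where $q$ is now the order of the enlarged ground field. After a further enlargement, $\sW\cong\sL(-1/2)$ on a dense open of $C'$.

Weil restriction gives an abelian variety over the original function field of $C$ whose $H^1$ contains $\sL(-1/2)$. By the isogeny theorem of Zarhin and Mori \cite{Zar}, this $H^1$ is semisimple, and some simple factor has as its $H^1$ a multiple of the sum of the companions of $\sL(-1/2)$. These companions are everywhere unramified. So that factor extends to an abelian scheme over $C$.
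\end{proof}

\begin{thm}\label{thm:main}
Let $\sL$ be admissible on a complete curve $C/\F_q$. Conditions (1), (2) and (3) of the introduction are equivalent. If they hold, then $E_\Gamma\cong E$ and Conjecture \ref{conj} is true for $\sL$. Moreover $X$ can be chosen to carry an everywhere versal Barsotti-Tate $\cO_{E_v}$-module whose Dieudonn\'e isocrystal is on $C'$ a constant twist of the $v$-adic companion of $\sL$.
\end{thm}

\begin{proof}
Assume (1). Proposition \ref{prop:G} provides a finite \'etale cover $C'$ and a Frobenius twist $C'^{(p^m)}$ to which Sections \ref{sec:sht} and \ref{sec:alg} apply. Theorem \ref{thm:quot} and Proposition \ref{prop:pair} give (3), with the map $C'\to C'^{(p^m)}\to X$. They also give the last assertion.

Proposition \ref{prop:hecke}(1) gives infinitely many curves as in (2) for $C'^{(p^m)}$, hence for $C'$. Their images in $C\times C$ are infinite in number, and they satisfy (2) by Lemma \ref{lem:ad}.

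If (1) fails, every curve as in (2) is a component of $J(x)=J(y)$, by Proposition \ref{prop:J}. So (2) fails. Proposition \ref{prop:av} gives (3)$\Rightarrow$(1) and the remaining assertions.
\end{proof}

\begin{cor}\label{cor:core}
Let $\sL$ be admissible on a complete curve $C/\F_q$. Let $a,b\colon Z\to C_\F$ be finite separable maps without a core, that is, with $a^*\F(C)\cap b^*\F(C)=\F$. If $a^*\Ad\sL\cong b^*\Ad\sL$, then $d(\sL)=1$ and all conclusions of Theorem \ref{thm:main} hold.
\end{cor}

\begin{proof}
If $d(\sL)\ge2$, the function $J\circ a=J\circ b$ of Proposition \ref{prop:J} lies in the intersection.
\end{proof}

Definition \ref{def:d} makes sense on a smooth projective variety of any dimension, since $E$ is still a number field \cite{Del12}.

\begin{cor}\label{cor:higher}
Let $\sL$ be admissible on a smooth, projective, geometrically connected variety $V/\F_q$, with $N\mathfrak d_x\le q_x$ for all closed points $x$. Then on a dense open subset of $V$, the local system $\sL(-1/2)$ is a summand of the $R^1$ of an abelian scheme.
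\end{cor}

\begin{proof}
We may assume $\dim V\ge2$. By \cite{KP}, there is an open $U\subset V$ with complement of codimension at least 2 for which it suffices to know two things. All crystalline companions of $\sL$ must exist, and Conjecture \ref{conj} must hold on one complete curve $C\subset U$ that is a complete intersection of smooth ample divisors.

The companions exist by \cite{Ked}. Such a curve exists by Bertini's theorem over finite fields. By the Lefschetz theorem $\sL|_C$ is admissible, and the hypothesis gives $d(\sL|_C)=1$. Apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
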